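# A degree-four criterion for enough vector bundles on proper groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nistor and Troitsky proved that, for a bundle of compact Lie groups with finite holonomy, the K-theory of finite-dimensional equivariant vector bundles is the K-theory of the groupoid C\*-algebra. We find the necessary and sufficient condition for such a theorem, for every proper groupoid with compact orbit space that is locally an action of a compact Lie group. The condition is that some rational cohomology class of degree four be positive definite on every isotropy Lie algebra. It also characterizes global quotients, and so confirms a conjecture of Pardon in the compact case. The main tool is a family of characters of $U(n)$ that are Gaussian to high order along prescribed subgroups. These characters also show that $SU(n)$ is a compact amalgamation base for every $n$, answering a question of Bergman.

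## 1. Introduction

Groupoids, Lie groups and the spaces they act on are second countable, locally compact and Hausdorff, apart from classifying spaces. Vector bundles are complex, equivariant and of finite rank. Cohomology has rational coefficients.

By a *compact Lie orbispace* we mean a proper groupoid $\mathcal G$ with Haar system and compact orbit space which, locally on the orbit space, is Morita equivalent to $G\ltimes Z$ for some compact Lie group $G$. Examples are:

- bundles of compact Lie groups over compact spaces;
- proper cocompact actions of Lie groups, by the slice theorem;
- proper Lie groupoids with compact orbit space, by linearization [Zu].

If $Y$ is a cocompact $\mathcal G$-space, then $\mathcal G\ltimes Y$ is again a compact Lie orbispace. Write $VK^*_{\mathcal G}(Y)$ for the K-theory of its vector bundles. There is a natural map
$$VK^*_{\mathcal G}(Y)\longrightarrow K_*(C^*(\mathcal G\ltimes Y)).\tag{1}$$

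### Previous results

Nistor and Troitsky [NT] proved that (1) is an isomorphism when $\mathcal G\to B$ is a bundle of compact Lie groups with representation theoretic finite holonomy and $Y=B$. It is also an isomorphism for proper cocompact actions of almost connected groups (Phillips [Ph]) and of discrete groups (Lück–Oliver [LO]). Emerson and Meyer [EM] showed that it suffices to have *enough vector bundles*, which is condition (d) below. The problem is then to decide when these bundles exist.

The strongest general existence theorem is due to Pardon [Pa]: there are enough vector bundles if all isotropy groups are **finite**. Becerra and Lupercio [BL] recently gave another proof for orbifolds, with explicit ranks. For positive-dimensional isotropy the statement is false. Pardon conjectured that the existence of enough vector bundles is then "a purely cohomological question" [Pa, Remark 1.7], without proposing a criterion.

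### New results

For a vector bundle $V$ put
$$p(V)=2\,\mathrm{ch}_2(V)=c_1(V)^2-2c_2(V)\in H^4(\mathcal G).$$
For a compact Lie group $H$, Chern–Weil theory identifies $H^4(BH)\otimes\mathbb R$ with the invariant quadratic forms on $\mathfrak h$. We normalize this so that $p(\rho)$ is the form $-\operatorname{tr}(d\rho(\xi)^2)$ for each representation $\rho$.

Call $q\in H^4(\mathcal G)$ **positive** if its restriction to every isotropy group $\mathcal G_x$ is a positive definite form. Call $V$ **faithful** if every $\mathcal G_x$ acts faithfully on $V_x$.

**Theorem A.** *Let $\mathcal G$ be a compact Lie orbispace. A class $q\in H^4(\mathcal G)$ is positive if and only if $mq=p(V)$ for some integer $m\ge1$ and some faithful vector bundle $V$.*

**Theorem B.** *For a compact Lie orbispace $\mathcal G$ the following are equivalent.*

- (a) *$H^4(\mathcal G)$ contains a positive class.*
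- (b) *$\mathcal G$ has a faithful vector bundle.*
- (c) *$\mathcal G$ is Morita equivalent to $U(n)\ltimes Z$ for some $n$ and some compact $Z$.*
- (d) *Every irreducible representation of every $\mathcal G_x$ occurs in the fibre at $x$ of a vector bundle on $\mathcal G$.*
- (e) *The map (1) is an isomorphism for every cocompact $\mathcal G$-space $Y$.*

The main new implication is (a)⇒(b). If the isotropy groups are finite, then $q=0$ is positive, so this contains the compact case of Pardon's global quotient theorem. Theorem B also contains the isomorphism theorems of [NT] and [LO], and that of [Ph] for Lie groups. Section 6 gives the resulting exact criteria for gauge actions with arbitrary holonomy and for arbitrary Lie groups. We do not treat noncompact orbit spaces or bound the ranks.

The method also settles a problem about compact groups. A compact group $H$ is an *amalgamation base* if any two compact groups containing $H$ embed in a common compact group by maps that agree on $H$. Bergman [Be, Question 20] asked whether $S^1$ and $SU(n)$ are amalgamation bases. Thom [Th] recently proved this for $S^1$, $SU(2)$ and $SO(3)$, and left $SU(n)$ open for $n\ge3$.

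**Theorem C.** *Let $G_1,G_2$ be compact Lie groups with a common closed subgroup $H$. They embed in a compact group, compatibly on $H$, if and only if $\mathfrak g_1$ and $\mathfrak g_2$ have $\mathrm{Ad}$-invariant inner products that agree on $\mathfrak h$.*

*A compact Lie group is an amalgamation base if and only if its real adjoint representation is zero or irreducible. In particular, every $SU(n)$ is an amalgamation base.*

The necessity of these conditions is the invariant-metric obstruction of [Be]. Their sufficiency is new.

### Method

We extend bundles cell by cell and adjust characteristic classes by clutching, as in [LO, Pa]. Those papers rely on the regular representation of a finite group, for which there is no finite-dimensional analogue here. Instead, we kill each obstruction by replacing a bundle $V$ of rank $n$ by the associated bundle $W(V)$, for a suitable representation $W$ of $U(n)$. Composing with representations of $U(n)$ is Bergman's strategy for amalgams, also used in [Th]. Adams operations play a similar role in [BL].

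The character of $W$ is a small perturbation of a truncated heat kernel. We construct the perturbation by the Hörmander–Bombieri method of solving $\bar\partial$ with singular weights.

## 2. Preliminaries

Morita equivalence means equivalence of the associated topological stacks. The group $H^*(\mathcal G)$ is the sheaf cohomology of the nerve, and is Morita invariant. For a compact Lie group $G$ and a compact $G$-space $Z$, it is the Čech Borel cohomology $H^*_G(Z)$.

We use the standard *continuity* property: both $H^4_G$ and the set of isomorphism classes of $G$-vector bundles turn inverse limits of compact $G$-spaces into direct limits. Adding trivial bundles on open and closed subsets, we may always assume that ranks are constant.

Equivariant maps are injective on stabilizers. Hence positivity and faithfulness are preserved by pullback along them.

**Lemma 2.1.** *The set of points where a class is positive, or where a bundle is faithful, is open.*

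*Proof.* Work in a compact $G$-space. By the slice theorem, an orbit is an equivariant retract of a neighbourhood. By continuity, the class or bundle is pulled back from the orbit on a smaller neighbourhood. ∎

**Lemma 2.2.** *Condition (b) implies condition (c).*

*Proof.* Let $V$ be faithful of rank $n$. Give it an invariant Hermitian metric, by averaging in charts and using a partition of unity on the orbit space. Let $F$ be the unitary frame bundle. In each chart, the compact Lie group acts freely on the frames, so the quotient map is a principal bundle by Gleason's theorem. Thus $Z=F/\mathcal G$ is compact Hausdorff, and $F$ is a Morita equivalence between $\mathcal G$ and $U(n)\ltimes Z$. ∎

## 3. Gaussian characters of the unitary group

Identify $T=\mathbb R^n/2\pi\mathbb Z^n$ with the diagonal torus of $U(n)$, and put
$$T_{\mathbb C}=\mathbb C^n/2\pi i\mathbb Z^n=\mathbb R^n+iT.$$
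Both carry the standard flat metric. The dot product on $\mathbb C^n$ is complex bilinear. We view characters of $U(n)$ as Laurent polynomials $\sum_{\lambda\in\mathbb Z^n}\mu(\lambda)e^{\lambda\cdot\zeta}$ on $T_{\mathbb C}$.

Let $A\subset T$ be a closed subgroup, possibly disconnected, with Lie algebra $\mathfrak a\subset\mathbb R^n$. Put $A_{\mathbb C}=\mathfrak a+iA$. An *isometric embedding* of $A$ is a continuous injective homomorphism $\phi:A\to T$ whose differential preserves inner products. It extends holomorphically to $A_{\mathbb C}\to T_{\mathbb C}$.

**Theorem 3.1.** *Let $\mathcal A$ be a finite set of closed subgroups of $T$, and let $N\ge1$. For every sufficiently large integer $t$, there is a faithful representation $W$ of $U(n)$ whose character $f$ has the following properties for all $A\in\mathcal A$.*

- $(I_A)$: *$f\circ\phi=f$ on $A_{\mathbb C}$, for every isometric embedding $\phi$ of $A$.*
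- $(G_{A,N})$: *for each $a\in A_{\mathbb C}$, as $\nu\to0$ in $\mathfrak a^\perp\otimes\mathbb C$,*
$$f(a+\nu)=f(a)\,e^{t\nu\cdot\nu/2}+O(|\nu|^N).$$

In the proof, $t$ is a large integer. The letters $c,C$ denote positive constants independent of $t$, which may change from line to line.

### 3.1. Enlarging the family

A subgroup $A$ has only finitely many isometric embeddings. Indeed, each is given by $n$ characters of $A$ whose differentials have norm at most $1$.

Define the *size* of $A$ to be $(\dim A,|\pi_0A|)$, ordered lexicographically. This is a well-order, and proper closed subgroups have smaller size.

Add to $\mathcal A$ the groups $0$, $T$ and $\{\theta_i=\theta_j\}$ for $i<j$. Then add all images under isometric embeddings, and call the result $\mathcal A_0$. Let $\mathcal A_{k+1}\supset\mathcal A_k$ be the finite set of isometric images of the groups $A\cap B$ with $A,B\in\mathcal A_k$. For $k\ge1$, each member of $\mathcal A_{k+1}\setminus\mathcal A_k$ is isomorphic to a proper subgroup of a member of $\mathcal A_k\setminus\mathcal A_{k-1}$. The largest size of a new member therefore decreases, and the process stops.

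So we may assume that **$\mathcal A$ contains the groups just listed and is closed under intersections and isometric embeddings.**

Let $d_A$ be the distance to $A_{\mathbb C}$ in $T_{\mathbb C}$. There is $C_0$ with
$$d_{A\cap B}\le C_0(d_A+d_B)\qquad(A,B\in\mathcal A).\tag{2}$$
For real parts this is linear algebra. For imaginary parts it holds because $T/(A\cap B)\to T/A\times T/B$ is a smooth embedding of compact manifolds.

Let $L_A\subset\mathbb Z^n$ be the group of characters trivial on $A$. It is a full lattice in $\mathfrak a^\perp$. Write $L_A^*\subset\mathfrak a^\perp$ for its dual lattice and $v_A$ for its covolume. Since $\operatorname{vol}T=\operatorname{vol}A\cdot\operatorname{vol}(T/A)$, we have $v_A=\operatorname{vol}(A)/(2\pi)^{\dim A}$. Thus $v_{\phi A}=v_A$ for every isometric embedding $\phi$.

Fix $r\in(0,1)$ so small that, for all $A\in\mathcal A$:

- every nonzero vector of $L_A^*$ has length at least $r$;
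- the map $(a,\nu)\mapsto a+\nu$ identifies $A_{\mathbb C}\times\{\nu\in\mathfrak a^\perp\otimes\mathbb C:|\nu|<r\}$ with $U_A=\{d_A<r\}$, and $d_A(a+\nu)=|\nu|$.

### 3.2. A convex body adapted to the family

Let $\mathcal S$ be the set of Lie algebras of members of $\mathcal A$. Write $\pi_{\mathfrak a}$ for orthogonal projection onto $\mathfrak a$. Choose a rational $\eta>0$ with $(1+4C_0^2)\eta^2<1$. Put $\eta_{\mathfrak b}=\eta^{1+\dim\mathfrak b}$ and $\delta=\eta^{n+1}$. For $\mathfrak a\in\mathcal S$ define
$$P_{\mathfrak a}=\{x\in\mathfrak a:\ |\pi_{\mathfrak b}x|^2\le1-\eta_{\mathfrak b}^2\ \text{ for all }\mathfrak b\in\mathcal S,\ \mathfrak b\subset\mathfrak a\},\qquad P=P_{\mathbb R^n}.$$
The set $P$ is a convex neighbourhood of $0$ contained in the unit ball.

An isometric embedding $\phi$ with $\phi A=A'$ matches the members of $\mathcal A$ inside $A$ with those inside $A'$. Hence $d\phi(P_{\mathfrak a})=P_{\mathfrak a'}$. In particular, $P$ is invariant under the symmetric group $S_n$.

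**Lemma 3.2.** *For $\mathfrak a\in\mathcal S$,*
$$P_{\mathfrak a}+\{y\in\mathfrak a^\perp:|y|\le\delta\}\ \subset\ P\ \subset\ P_{\mathfrak a}+\mathfrak a^\perp.$$

*Proof.* The second inclusion is clear. Suppose that $x$ belongs to the left-hand set but not to $P$. Choose $s\in(0,1)$ with $z=sx\in\partial P$, and $\mathfrak b\in\mathcal S$ with $|\pi_{\mathfrak b}z|^2=1-\eta_{\mathfrak b}^2$.

The point $x$ satisfies the constraints indexed by subspaces of $\mathfrak a$, so $z$ satisfies them strictly. Thus $\mathfrak b\not\subset\mathfrak a$, and $\mathfrak c=\mathfrak a\cap\mathfrak b$ has smaller dimension than $\mathfrak b$.

Since $|z|\le1$, we have $d(z,\mathfrak b)\le\eta_{\mathfrak b}$. Also $d(z,\mathfrak a)\le\delta\le\eta_{\mathfrak b}$. By (2),
$$|\pi_{\mathfrak c}z|^2=|z|^2-d(z,\mathfrak c)^2\ge1-(1+4C_0^2)\eta_{\mathfrak b}^2>1-\eta_{\mathfrak c}^2.$$
This contradicts $z\in P$. ∎

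### 3.3. The truncated Gaussian

Put $\gamma(\lambda)=e^{-|\lambda|^2/(2t)}$ and $\Lambda=\mathbb Z^n\cap t^2P$. Define
$$g(\zeta)=\sum_{\lambda\in\Lambda}\gamma(\lambda)e^{\lambda\cdot\zeta},\qquad
\Phi(x)=\max_{\lambda\in t^2P}\Big(\lambda\cdot x-\frac{|\lambda|^2}{2t}\Big).$$
The function $\Phi$ is convex and $t^2$-Lipschitz on $\mathbb R^n$. We also view it as a plurisubharmonic function on $T_{\mathbb C}$, through $x=\operatorname{Re}\zeta$.

By Lemma 3.2, for $x\in\mathfrak a$ the maximum can be taken over $t^2P_{\mathfrak a}$. For $x+y$, with $y\in\mathfrak a^\perp$ and $|y|\le1\le\delta t$, the normal component of the maximizer is $ty$. Therefore
$$\Phi\circ\phi=\Phi\ \text{ on }A_{\mathbb C},\qquad
\Phi(a+\nu)=\Phi(a)+\tfrac t2|\operatorname{Re}\nu|^2\ \text{ on }U_A.\tag{3}$$

Call a function $h$, depending on $t$, **negligible** on a set if there is $c>0$ such that $|h|\le e^{-ct+\Phi}$ on that set for all large $t$. Multiplication by a fixed power of $t$ preserves this property.

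A character $\chi$ of $A$ has a differential $\lambda_\chi\in\mathfrak a$. It extends holomorphically to $A_{\mathbb C}$, with $|\chi(a)|=e^{\lambda_\chi\cdot\operatorname{Re}a}$. Put
$$g_A=v_A^{-1}(2\pi t)^{(n-\dim A)/2}\sum_{\chi:\ \lambda_\chi\in t^2P_{\mathfrak a}}\gamma(\lambda_\chi)\,\chi.$$
Then $g_{\phi A}\circ\phi=g_A$ for every isometric embedding $\phi$.

**Lemma 3.3.** *The function $g(a+\nu)-g_A(a)e^{t\nu\cdot\nu/2}$ is negligible on $U_A$.*

*Proof.* The $\lambda\in\mathbb Z^n$ restricting to $\chi$ form a coset $\lambda_\chi+w+L_A$ with $w\in\mathfrak a^\perp$. Their contribution to $g(a+\nu)$ is
$$\gamma(\lambda_\chi)\chi(a)\sum_{u\in w+L_A,\ \lambda_\chi+u\in t^2P}\gamma(u)e^{u\cdot\nu}.$$
By Lemma 3.2, the sum is empty unless $\lambda_\chi\in t^2P_{\mathfrak a}$. In that case it includes all $u$ with $|u|\le\delta t^2$, and the omitted terms total $O(e^{-\delta t^2})$, uniformly in $w$ and $\nu$.

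By Poisson summation, the sum over all of $w+L_A$ equals
$$v_A^{-1}(2\pi t)^{(n-\dim A)/2}\sum_{k\in L_A^*}e^{2\pi ik\cdot w}\,e^{t(\nu-2\pi ik)\cdot(\nu-2\pi ik)/2}.$$
For $k\ne0$, the real part of $(\nu-2\pi ik)\cdot(\nu-2\pi ik)$ is at most $r^2-(2\pi|k|-r)^2\le-|k|^2$. These terms therefore total $O(e^{-ct})$.

The terms with $k=0$ give $g_A(a)e^{t\nu\cdot\nu/2}$. Finally, only $O(t^{2n})$ characters $\chi$ contribute, and each satisfies $|\gamma(\lambda_\chi)\chi(a)|\le e^{\Phi(a)}\le e^{\Phi(a+\nu)}$. ∎

Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Lemma 3.4.** *Let $h$ be holomorphic on $T_{\mathbb C}$, with $|h|\le e^{-ct+\Phi+t^{-3}\langle x\rangle}$. For large $t$, its Laurent coefficients $h_\lambda$ vanish outside $\Lambda$ and satisfy $|h_\lambda|\le e^{1-ct}\gamma(\lambda)$. In particular, $h$ is negligible.*

*Proof.* Integration over $x+iT$ gives, for every $x\in\mathbb R^n$,
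$$|h_\lambda|\le\exp\big(-ct+\Phi(x)+t^{-3}\langle x\rangle-\lambda\cdot x\big).$$
If $\lambda\in\Lambda$, take $x=\lambda/t$. Then $\Phi(x)=|\lambda|^2/(2t)$ and $|x|\le t$, which gives the stated bound.

If $\lambda\notin\Lambda$, there is $\mathfrak b\in\mathcal S$ with $|\pi_{\mathfrak b}\lambda|>s:=t^2(1-\eta_{\mathfrak b}^2)^{1/2}$. The squares of both sides are rational, with denominators bounded independently of $t$ and $\lambda$. Hence $|\pi_{\mathfrak b}\lambda|\ge s+c't^{-2}$ for a fixed $c'>0$. Let $x\to\infty$ in the direction $\pi_{\mathfrak b}\lambda$. On this ray $\Phi(x)\le s|x|$, so $h_\lambda=0$ once $t^{-3}<c't^{-2}$.

The last assertion follows from $|\Lambda|=O(t^{2n})$ and $|\gamma(\lambda)e^{\lambda\cdot\zeta}|\le e^\Phi$ for $\lambda\in\Lambda$. ∎

### 3.4. Interpolation

We use Hörmander's $L^2$ theorem in the following form; see [Hö] and [De, Ch. VIII, §6]. It applies because $T_{\mathbb C}$ is Stein and its metric is flat.

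> Let $\psi=\psi_0+\psi_1$ on $T_{\mathbb C}$. Assume that $\psi_0\not\equiv-\infty$ is plurisubharmonic, and that $\psi_1$ is smooth with Levi form at least $\kappa\cdot\mathrm{Id}$ for a continuous function $\kappa>0$. If $\omega$ is a $\bar\partial$-closed $(0,1)$-form and $J=\int\kappa^{-1}|\omega|^2e^{-\psi}$ is finite, then $\bar\partial u=\omega$ has a solution with $\int|u|^2e^{-\psi}\le C_nJ$.

A holomorphic function *vanishes to order $N$* on a set if all its derivatives of order less than $N$ vanish there.

**Lemma 3.5.** *Let $A\in\mathcal A$, and let $\mathcal B\subset\mathcal A$ consist of groups not containing $A$. Given $N$, there is $N'\ge N$ with the following property.*

*Suppose $E$ is holomorphic and negligible on $U_A$, and vanishes to order $N'$ on $(A\cap B)_{\mathbb C}$ for every $B\in\mathcal B$. Then, for large $t$, there is a negligible holomorphic function $h$ on $T_{\mathbb C}$ such that $h-E$ vanishes to order $N$ on $A_{\mathbb C}$, and $h$ vanishes to order $N$ on $B_{\mathbb C}$ for every $B\in\mathcal B$.*

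*Proof.* Put $M=N+n$ and $N'=2(M+1)(|\mathcal B|+1)$. If $A=T$, take $h=E$. Assume from now on that $A\ne T$.

*Step 1: cutting off.* Choose a smooth nondecreasing $\vartheta:[0,\infty)\to[0,1]$ with $\vartheta(s)=s$ near $0$ and $\vartheta(s)=1$ for $s\ge r^2/4$. For $B\in\mathcal B\cup\{A\}$, put $\sigma_B=\vartheta(d_B^2)$. This function is smooth, has bounded gradient, and is comparable to $\min(1,d_B)^2$. Set
$$\sigma=\prod_{B\in\mathcal B}\sigma_B,\qquad S=\{\sigma_A\le\sigma/2\}\subset\{d_A\le r/2\}.$$

Apply the Schwarz lemma on balls of radius $t^{-2}$ centred on $(A\cap B)_{\mathbb C}$. On such a ball $\Phi$ varies by at most $2$. We obtain
$$|E|\le Ct^{2N'}e^{-ct+\Phi}\min(1,d_{A\cap B})^{N'}\quad\text{on }U_A,$$
the estimate outside these balls being immediate.

On $S$ we have $\sigma_A\le\sigma_B$, so (2) gives $\min(1,d_{A\cap B})^2\le C\sigma_B$. At each point, choose the $B$ with $\sigma_B$ smallest. Then $\sigma_B\le\sigma^{1/|\mathcal B|}$, and after decreasing $c$ we get
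$$|E|\le e^{-ct+\Phi}\sigma^{M+1}\quad\text{on }S.\tag{4}$$
This also holds if $\mathcal B$ is empty, since then $\sigma=1$.

Choose a smooth $\tau_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Put $\tau=\tau_0(\sigma_A/\sigma)$ where $\sigma>0$. Then $\tau$ vanishes outside $S$ and $|d\tau|\le C/\sigma$. Moreover $\sigma\le4\sigma_A$ wherever $d\tau\ne0$.

By (4), the function $\tau E$, extended by zero, is locally Lipschitz on $T_{\mathbb C}$. The $\bar\partial$-closed form $\omega=\bar\partial(\tau E)=E\,\bar\partial\tau$ satisfies
$$|\omega|^2\le e^{-ct+2\Phi}(\sigma_A\sigma)^M.\tag{5}$$

*Step 2: the weight.* We claim that $\psi_0=2\Phi+M\log(\sigma_A\sigma)$ is plurisubharmonic for large $t$. It is the sum over $B\in\mathcal B\cup\{A\}$ of the functions $s\Phi+M\log\sigma_B$, where $s=2/(|\mathcal B|+1)$.

Where $d_B>r/2$, such a function equals $s\Phi$. On $U_B$, by (3), it equals
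$$s\Phi(b)+M\log|\nu|^2+\Big(\frac{st}2|\operatorname{Re}\nu|^2+M\log\frac{\vartheta(|\nu|^2)}{|\nu|^2}\Big).$$
The first two terms are plurisubharmonic. The last logarithm is smooth on $|\nu|\le r$ and independent of $t$, so the bracket is plurisubharmonic for large $t$. This proves the claim.

*Step 3: solving.* Take $\psi_1=2t^{-3}\langle x\rangle$, whose Levi form is at least $\frac12t^{-3}\langle x\rangle^{-3}\,\mathrm{Id}$. By (5) and the $L^2$ theorem, there is $u$ with $\bar\partial u=\omega$ and
$$\int|u|^2(\sigma_A\sigma)^{-M}e^{-2\Phi-\psi_1}\le Ct^3e^{-ct}\int_{\mathbb R^n}\langle x\rangle^3e^{-2t^{-3}\langle x\rangle}dx\le e^{-ct/2}.\tag{6}$$
Here we used that the last integral grows polynomially in $t$.

The function $h=\tau E-u$ is holomorphic. By (4) and (6),
$$\int|h|^2\sigma^{-M}e^{-2\Phi-\psi_1}\le e^{-ct}.\tag{7}$$
The mean value inequality on balls of radius $t^{-2}$ gives $|h|\le e^{-ct+\Phi+t^{-3}\langle x\rangle}$, with a smaller $c$. So $h$ is negligible by Lemma 3.4.

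*Step 4: vanishing.* If $F$ is holomorphic and $|F|^2|\zeta-b|^{-2M}$ is integrable near $b$, then $F$ vanishes at $b$ to order at least $M-n=N$. For $b\in B_{\mathbb C}$ we have $\sigma\le C|\zeta-b|^2$. So (7) shows that $h$ vanishes to order $N$ on $B_{\mathbb C}$.

Near a point of $A_{\mathbb C}$ lying in no $B_{\mathbb C}$, we have $\tau=1$ and $h-E=-u$. There (6) gives the required vanishing. At the remaining points of $A_{\mathbb C}$, both $h$ and $E$ vanish to order $N$. ∎

### 3.5. An exact solution

**Lemma 3.6.** *For every $N$ and all large $t$, there is a holomorphic $f$ on $T_{\mathbb C}$, with $f-g$ negligible, that satisfies $(I_A)$ and $(G_{A,N})$ for all $A\in\mathcal A$.*

*Proof.* Partition $\mathcal A$ into classes $\mathcal C_1,\mathcal C_2,\dots$ of isometrically isomorphic groups, ordered by nondecreasing size. We prove the assertion for $A\in\mathcal C_1\cup\dots\cup\mathcal C_j$, and for all $N$, by induction on $j$. For $j=0$ take $f=g$.

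Fix $j$ and $N$. For $A\in\mathcal C_j$ put $\mathcal B_A=(\mathcal C_1\cup\dots\cup\mathcal C_j)\setminus\{A\}$. No member of $\mathcal B_A$ contains $A$. Choose $N'$ as in Lemma 3.5 for all the pairs $(A,\mathcal B_A)$. Let $f$ solve the problem for $j-1$ and $N'$.

For $A\in\mathcal C_j$, let $F_A$ be the average of $f\circ\phi$ over all isometric embeddings $\phi$ of $A$. Then $F_{\phi A}\circ\phi=F_A$. Define
$$E_A(a+\nu)=f(a+\nu)-F_A(a)e^{t\nu\cdot\nu/2}\quad\text{on }U_A.$$
By Lemma 3.3, the identity $g_{\phi A}\circ\phi=g_A$ and (3), the function $F_A-g_A$ is negligible on $A_{\mathbb C}$. Since $|e^{t\nu\cdot\nu/2}|\le e^{t|\operatorname{Re}\nu|^2/2}$, Lemma 3.3 and (3) then show that $E_A$ is negligible.

Let $D=A\cap B$ with $B\in\mathcal B_A$. The group $D$ and all the $\phi D$ lie in an earlier class. For $b\in D_{\mathbb C}$, $\nu'\in(\mathfrak a\cap\mathfrak d^\perp)\otimes\mathbb C$ and $\nu\in\mathfrak a^\perp\otimes\mathbb C$, the inductive hypothesis gives
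$$f(b+\nu'+\nu)=f(b)e^{t(\nu'\cdot\nu'+\nu\cdot\nu)/2}+O(|\nu'+\nu|^{N'}),$$
$$f(\phi(b+\nu'))=f(b)e^{t\nu'\cdot\nu'/2}+O(|\nu'|^{N'}).$$
The second line uses $(G_{\phi D,N'})$, $(I_D)$ and the fact that $d\phi$ is isometric. Hence $E_A$ vanishes to order $N'$ on $D_{\mathbb C}$.

Let $h_A$ be given by Lemma 3.5, and put $\tilde f=f-\sum_{A\in\mathcal C_j}h_A$. Along the groups of the earlier classes, $\tilde f$ agrees with $f$ to order $N$. For $A\in\mathcal C_j$,
$$\tilde f(a+\nu)=F_A(a)e^{t\nu\cdot\nu/2}+O(|\nu|^N).$$
This gives $(G_{A,N})$ and $(I_A)$, and completes the induction. ∎

### 3.6. Positivity, and the proof of Theorem 3.1

Take $f$ from Lemma 3.6. By Lemma 3.4,
$$f=\sum_{\lambda\in\Lambda}\mu(\lambda)e^{\lambda\cdot\zeta},\qquad\mu(\lambda)=\gamma(\lambda)\big(1+O(e^{-ct})\big)\tag{8}$$
uniformly on $\Lambda$. Put $\mu=0$ outside $\Lambda$. By $(I_T)$, the function $f$ is symmetric.

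Let $\Lambda^+$ be the set of dominant weights in $\Lambda$, and let $s_\lambda$ be the irreducible character of $U(n)$ with highest weight $\lambda$. For $\lambda\in\Lambda^+$, all weights of $s_\lambda$ lie in the convex hull of $S_n\lambda$, hence in $\Lambda$. By a dimension count, these $s_\lambda$ form a basis of the symmetric Laurent polynomials supported in $\Lambda$. So $f=\sum_{\lambda\in\Lambda^+}m_\lambda s_\lambda$. Weyl's character formula gives
$$m_\lambda=\sum_{w\in S_n}\operatorname{sgn}(w)\,\mu(\lambda+\beta_w),\qquad\beta_w=\varrho-w\varrho,$$
where $\varrho$ is half the sum of the positive roots.

Each $\beta_w$ is a sum of positive roots. Since $|w\varrho|=|\varrho|$, we have
$$\gamma(\lambda+\beta_w)=\gamma(\lambda)\,e^{-(\lambda+\varrho)\cdot\beta_w/t}\le\gamma(\lambda).\tag{9}$$

We next bound the terms lost by truncation. Suppose $\lambda\in\Lambda^+$ and $\lambda+\beta_w\notin\Lambda$. Write $\beta_w=\sum\alpha_i$ with positive roots $\alpha_i$, and let $\mathfrak a=\bigcap\alpha_i^\perp\in\mathcal S$. Then $\pi_{\mathfrak a}(\lambda+\beta_w)=\pi_{\mathfrak a}\lambda\in t^2P_{\mathfrak a}$. Lemma 3.2 forces $d(\lambda+\beta_w,\mathfrak a)>\delta t^2$. As $\lambda$ is dominant,
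$$\lambda\cdot\beta_w=\sum_i|\lambda\cdot\alpha_i|\ge ct^2.$$
Thus $\gamma(\lambda+\beta_w)\le e^{-ct}\gamma(\lambda)$ for these terms.

Combining this with (8), (9) and Weyl's denominator formula, we obtain
$$\frac{m_\lambda}{\gamma(\lambda)}=\prod_{\alpha>0}\big(1-e^{-(\lambda+\varrho)\cdot\alpha/t}\big)+O(e^{-ct})$$
uniformly on $\Lambda^+$. Since $(\lambda+\varrho)\cdot\alpha\ge1$, the product is at least $(2t)^{-n(n-1)/2}$. Therefore $\operatorname{Re}m_\lambda>0$ for all $\lambda\in\Lambda^+$, once $t$ is large.

Fix such an integer $t$. The conditions of the theorem are homogeneous linear equations in the $m_\lambda$ with rational coefficients. Indeed, $(I_A)$ equates sums of coefficients $\mu(\lambda)$. Condition $(G_{A,N})$ says that, for each character $\chi$ of $A$,
$$\sum_{\lambda|_A=\chi}\mu(\lambda)\big(e^{\lambda\cdot\nu}-e^{t\nu\cdot\nu/2}\big)=O(|\nu|^N),$$
and we can expand this in a rational basis of $\mathfrak a^\perp$.

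Thus $(\operatorname{Re}m_\lambda)$ is a positive solution. Approximate it by a positive rational solution and clear denominators. The result is the character of a representation $W$. For large $t$ we have $(1,0,\dots,0)\in\Lambda^+$, so $W$ contains the standard representation and is faithful. ∎

## 4. Extending vector bundles

An **operation** is a faithful unitary representation $W$ of some $U(n)$ such that
$$p(W)=c_W\,p(\mathbb C^n)\quad\text{in }H^4(BU(n))$$
for a positive integer $c_W$. If $V$ is a faithful bundle of rank $n$, then the associated bundle $W(V)$ is faithful and $p(W(V))=c_W\,p(V)$.

Operations are closed under composition, and include $V\mapsto V^{\oplus m}\oplus\mathbb C^l$ for $m\ge1$. The representation in Theorem 3.1 is an operation if $0\in\mathcal A$ and $N\ge3$, because the quadratic terms of $(G_{0,N})$ give $c_W=t\dim W$.

**Lemma 4.1.** *If $H$ is a compact Lie group and $q\in H^4(BH)$ is positive, then a positive integer multiple of $q$ is $p(V)$ for a faithful representation $V$.*

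*Proof.* First ignore faithfulness. If $H$ is connected, with simple ideals $\mathfrak h_i\subset\mathfrak h$, then
$$H^4(BH)=\operatorname{Sym}^2\big(\operatorname{Hom}(H,U(1))\otimes\mathbb Q\big)\oplus\bigoplus_i\mathbb Q\,p(\mathfrak h_i\otimes\mathbb C).$$
Diagonalize the first component of $q$ over $\mathbb Q$. This writes $q$ as a positive rational combination of the classes $p(\mathfrak h_i\otimes\mathbb C)$ and of classes $p(\chi)$ with $\chi$ one-dimensional. Now clear denominators.

For general $H$, induce from the identity component $H^0$. Since $q$ is $H$-invariant, this multiplies the form by $[H:H^0]$.

Finally, let $V_0$ be any faithful representation. For large $m$ the class $mq-p(V_0)$ is positive, so $k(mq-p(V_0))=p(V_1)$ for some $k\ge1$ and some $V_1$. Take $V=V_0^{\oplus k}\oplus V_1$. ∎

The next lemma is the reason that only degree four matters.

**Lemma 4.2.** *Let a compact Lie group $H$ act trivially on $S^d$, where $d\ge0$. Let $V$ be a faithful $H$-bundle of rank $n$ on $S^d$. Suppose $p(V)\in H^4(BH\times S^d)$ is pulled back from $BH$. Then $W(V)\cong S^d\times V_0$ for some operation $W$ and some representation $V_0$ of $H$.*

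*Proof.* There are finitely many closed abelian subgroups $J\subset H$ whose conjugates cover $H$. To see this, embed $H$ in a unitary group and take representatives of the stabilizers of its action on the full flag manifold. There are finitely many orbit types, and every element fixes a flag.

*Case $d=0$.* The two fibres $V_+,V_-$ have the same trace form. Diagonalizing their restrictions to $J$ gives embeddings $\iota_\pm:J\to T$ that induce the same metric. So $\iota_-\iota_+^{-1}$ is an isometric embedding of $A=\iota_+(J)$.

Apply Theorem 3.1 to these groups $A$ and the zero group, with $N=3$. By $(I_A)$, the characters of $W(V_+)$ and $W(V_-)$ agree on every $J$, hence on $H$. So these representations are isomorphic.

*Reduction for $d>0$.* Every $H$-bundle $E$ on $S^d$ decomposes as $\bigoplus_\rho\rho\otimes E_\rho$, with $\rho$ irreducible and $E_\rho$ an ordinary bundle. It suffices to find $W$ for which all the multiplicity bundles of $W(V)$ are stably trivial. A large multiple of $W(V)$ is then a product. For odd $d$ there is nothing more to do, since $\widetilde K^0(S^d)=0$.

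*Case $d=2k>0$.* For $h\in H$ put
$$\mathrm{ch}_h(E)=\sum_\rho\operatorname{tr}\rho(h)\,\mathrm{ch}(E_\rho)\in H^*(S^d;\mathbb C).$$
This depends only on the conjugacy class of $h$, and is compatible with restriction to subgroups containing $h$.

Fix one of the groups $J$. Apply the splitting principle to the multiplicity bundles of $V|_J$. We get a map $F\to S^d$, injective on cohomology, such that $V|_J$ pulls back to $\bigoplus_{j=1}^n\chi_j\otimes L_j$. Here the $\chi_j$ are characters of $J$ and the $L_j$ are line bundles. Let $A\subset T$ be the image of $(\chi_1,\dots,\chi_n)$, and put $x_j=c_1(L_j)$.

The class
$$p(V)=\sum_j(c_1(\chi_j)+x_j)^2\in H^4(BJ\times F)$$
is pulled back from $BJ$. Its Künneth components give
$$\sum_jc_1(\chi_j)\otimes x_j=0,\qquad\sum_jx_j^2=0.$$
The first equation says that $x=(x_1,\dots,x_n)$ lies in $\mathfrak a^\perp\otimes H^2(F;\mathbb R)$. The second says that $x\cdot x=0$.

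Apply Theorem 3.1 to all the groups $A$ obtained in this way and the zero group, with $N=k+2$. If $h\in J$ has image $a\in A_{\mathbb C}$, then
$$\mathrm{ch}_h(W(V))=f(a+x)\equiv f(a)e^{tx\cdot x/2}=f(a)\pmod{H^{\ge2N}(F;\mathbb C)}.$$
So the degree $2k$ part of $\mathrm{ch}_h(W(V))$ vanishes for every $h\in H$. By linear independence of characters, the Chern character of each $W(V)_\rho$ vanishes in degree $2k$. The Chern character is injective on $K^0(S^{2k})$, so these bundles are stably trivial. ∎

**Proposition 4.3.** *Let $G$ be a compact Lie group and $(Z,Z')$ a pair of compact $G$-spaces, with $Z'$ possibly empty. Let $q\in H^4_G(Z)$ be positive. Let $V$ be a faithful bundle on $Z'$ with $p(V)=q|_{Z'}$. Then there are an operation $W$ and a faithful bundle $\widetilde V$ on $Z$ with*
$$\widetilde V|_{Z'}\cong W(V),\qquad p(\widetilde V)=c_W\,q.$$

*Proof. Step 1: finite $G$-CW pairs.* Since operations compose, we may assume that $Z$ is obtained from $Z'$ by attaching one cell $G/H\times D^k$. If $k=0$, use Lemma 4.1, replace $V$ by a multiple, and add trivial summands to equalize the ranks.

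Let $k\ge1$. The pullback of $V$ to $\{eH\}\times S^{k-1}$ is a faithful $H$-bundle. Its class $p$ extends over $D^k$, because $q$ is defined on $Z$. By Lemma 4.2, this bundle becomes a product $S^{k-1}\times V_0$ after an operation $W$. Attaching $G\times_H(D^k\times V_0)$ gives a faithful extension $\widetilde V$ of $W(V)$.

The discrepancy $c_Wq-p(\widetilde V)$ is the image of some class
$$y\in H^4_G(Z,Z')\cong H^{4-k}(BH).$$
This group is zero unless $k=2$ or $k=4$.

In those two cases it is spanned by the classes $\mathrm{ch}_{2-k/2}(\rho)$ of the irreducible constituents $\rho$ of $V_0$. This is clear for $k=4$. For $k=2$, the space $H^2(BH)\otimes\mathbb R$ is dual to $\mathfrak h^H$. An element of $\mathfrak h^H$ acts on each $\rho$ by a scalar. If every $c_1(\rho)$ annihilates it, then it acts by zero on the faithful representation $V_0$, so it is zero.

Now replace $W,\widetilde V,V_0,y$ by their $m$-fold multiples, with $m\ge2$. For any integers $n_\rho$, there is an $H$-bundle $E$ on $S^k=D^k/S^{k-1}$ with fibre $V_0$ at the base point and
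$$[E]-[V_0]=\sum_\rho n_\rho\,\rho\otimes\beta,$$
where $\beta$ is the Bott class. This holds because every reduced K-class on $S^2$ or $S^4$ is represented in each rank at least $2$.

Use the pullback of $E$ to $D^k$ in place of $D^k\times V_0$. This leaves $\widetilde V|_{Z'}$ unchanged, and changes $p(\widetilde V)$ by the image of $2\sum_\rho n_\rho\,\mathrm{ch}_{2-k/2}(\rho)$. For sufficiently divisible $m$, we can choose the $n_\rho$ to make this sum equal to $y$.

*Step 2: compact pairs.* By Peter–Weyl, equivariant maps from $Z$ to finite-dimensional orthogonal representations separate points. Thus $(Z,Z')$ is an inverse limit of compact invariant pairs $(Z_i,Z_i')$ in such representations. By continuity, $q$ and $V$ descend to some stage, together with the equation $p(V)=q|_{Z'}$.

Positivity also holds at some stage. Let $\Sigma_i\subset Z_i$ be the set where it fails. These sets are compact by Lemma 2.1, and they form an inverse system. For $z=(z_i)\in Z$ we have $G_z=\bigcap_iG_{z_i}$. The descending chain condition for closed subgroups gives $G_z=G_{z_i}$ for large $i$, and then $z_i\notin\Sigma_i$. So $\varprojlim\Sigma_i$ is empty, and some $\Sigma_i$ is empty. The same argument on the $Z_i'$ gives faithfulness at some stage.

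By continuity and Lemma 2.1, the data and all the hypotheses extend from $(Z_i,Z_i')$ to a pair $(K,K')$ of invariant neighbourhoods in the representation. Choose these to be compact smooth submanifolds with boundary, with $K'\subset\operatorname{int}K$. Such a pair has the equivariant homotopy type of a finite $G$-CW pair [Il]. Apply Step 1 and pull back to $Z$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem A.** If $V$ is faithful, its trace forms are positive definite, so $p(V)$ is positive.

Conversely, let $q$ be positive. Cover the orbit space by finitely many compact sets $X_1,\dots,X_s$, each contained in a chart. Let $\mathcal G_j$ be the restriction of $\mathcal G$ over $X_1\cup\dots\cup X_j$. We show by induction that $\mathcal G_j$ has a faithful bundle whose class $p$ is a positive multiple of $q$. The case $j=0$ is vacuous.

Suppose $V$ is such a bundle on $\mathcal G_{j-1}$, with $p(V)=mq$. Over $X_j$, the groupoid is equivalent to $G\ltimes Z$ with $Z$ compact. Let $Z'\subset Z$ be the part lying over $X_1\cup\dots\cup X_{j-1}$.

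Apply Proposition 4.3 to $mq$ and $V|_{Z'}$. It gives an operation $W$ and a faithful extension of $W(V)|_{Z'}$ over $Z$. The bundle $W(V)$ is defined on all of $\mathcal G_{j-1}$, so clutching produces a faithful bundle on $\mathcal G_j$.

This bundle need not have the required class $p$ globally. However, by Lemma 2.2, its existence makes $\mathcal G_j$ equivalent to $U(n)\ltimes Z''$ with $Z''$ compact. Apply Proposition 4.3 again, now to the pair $(Z'',\varnothing)$ and the class $q|_{\mathcal G_j}$. This gives the required bundle on $\mathcal G_j$. ∎

**Proof of Theorem B.** Theorem A gives (a)⇔(b), and Lemma 2.2 gives (b)⇒(c).

(c)⇒(d). Every irreducible representation of a closed subgroup of a compact group occurs in the restriction of a representation of the whole group.

(d)⇒(b). For each $x$, a finite direct sum of bundles from (d) is faithful at $x$. By Lemma 2.1 and compactness of the orbit space, a finite sum of these is faithful everywhere.

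(d)⇒(e). Condition (d) passes to $\mathcal G\ltimes Y$ by pullback, using the fact quoted in (c)⇒(d). Emerson and Meyer [EM] prove that (1) is an isomorphism for a proper cocompact action whenever every irreducible representation of every stabilizer occurs in an equivariant vector bundle.

(e)⇒(d). Let $\mathcal G^0$ be the unit space, $O$ the orbit of $x$, and $\rho$ an irreducible representation of $\mathcal G_x$. The orbit $O$ is closed. Consider the cocompact $\mathcal G$-space
$$Y=(\mathcal G^0\times\{\infty\})\cup(O\times S^2)\subset\mathcal G^0\times S^2.$$
The open subset $O\times\mathbb R^2$ defines an ideal of $C^*(\mathcal G\ltimes Y)$ whose $K_0$ is $R(\mathcal G_x)\otimes\mathbb Z\beta$. So some class in $K_0(C^*(\mathcal G\ltimes Y))$ restricts to $\rho\otimes\beta\in K^0_{\mathcal G_x}(S^2)$.

By (e), this class is a difference of bundles on $Y$. One of them has nonzero $\rho$-isotypic part over $\{x\}\times S^2$, and hence at $(x,\infty)$. Its restriction to $\mathcal G^0\times\{\infty\}$ proves (d). ∎

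**Proof of Theorem C.** Suppose $G_1,G_2$ embed compatibly in a compact group. By Peter–Weyl and the descending chain condition, that group has a finite-dimensional representation faithful on both. Its trace forms are the required inner products.

Conversely, suppose such inner products exist. Agreement on $\mathfrak h$ is a rational linear condition, and positivity is an open condition. So there are positive classes $q_i\in H^4(BG_i)$ that agree on $BH$. By Lemma 4.1, there are faithful representations $V_i$ of $G_i$ with $p(V_i)=mq_i$ for a common $m$. Add trivial summands to make their dimensions equal.

Lemma 4.2 with $d=0$ gives an operation $W$ such that $W(V_1)|_H\cong W(V_2)|_H$. After a unitary conjugation, $W(V_1)$ and $W(V_2)$ are embeddings in one unitary group that agree on $H$.

Now suppose that $\mathfrak h$ is zero or irreducible. Then its invariant inner product is unique up to scale, so the criterion holds for every pair of compact Lie groups containing $H$. Given arbitrary compact Hausdorff groups $G_1,G_2\supset H$, apply it to every pair of Lie quotients in which $H$ embeds. Such quotients separate points. The product of the resulting unitary groups is therefore an amalgam.

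If $\mathfrak h$ is reducible, there are two nonproportional positive classes in $H^4(BH)$. Realize multiples of them by faithful representations $V_1,V_2$. The representations $V_i\oplus V_i^*$ embed $H$ in special unitary groups, whose invariant inner products are unique up to scale. These cannot agree on $\mathfrak h$, so there is no amalgam. ∎

## 6. Consequences and examples

**Corollary 6.1 (gauge actions).** *Let $\mathcal H\to B$ be any bundle of compact Lie groups over a compact base, and let $Y$ be a compact $\mathcal H$-space. The map*
$$VK^*_{\mathcal H}(Y')\to K_*(C^*(\mathcal H\ltimes Y'))$$
*is an isomorphism for all compact $\mathcal H$-spaces $Y'$ mapping equivariantly to $Y$ if and only if $H^4(\mathcal H\ltimes Y)$ contains a positive class. For $Y=B$, this is equivalent to representation theoretic finite holonomy.*

*Proof.* The first assertion is Theorem B for $\mathcal H\ltimes Y$.

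The holonomy condition of [NT] says that the space $\widehat{\mathcal H}$ of irreducible representations of the fibres is covered by compact open sets. The representations occurring in a vector bundle form such a set. Conversely, for a compact open set $S$, the $S$-isotypic parts of the spaces $L^2(\mathcal H_b)$ form a vector bundle. So the holonomy condition is (d) for $\mathcal H$. ∎

For example, let $B=S^1$, and let $(\mathcal H,Y)$ be the mapping torus of an automorphism of a pair $(G,F)$, where $F$ is a compact $G$-space. By the Wang sequence, the criterion is that the monodromy fix some positive class in $H^4_G(F)$.

**Corollary 6.2 (Lie groups).** *Let $G$ be a Lie group, possibly with infinitely many components. The map $VK^*_G(Y)\to K_*(C_0(Y)\rtimes G)$ is an isomorphism for all proper cocompact $G$-spaces $Y$ if and only if some class in $H^4(BG)$ is positive on every compact subgroup.*

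*Proof.* Such a class pulls back to a positive class on each $G\ltimes Y$, so Theorem B applies.

Conversely, let $K$ be a maximal compact subgroup of $G^0$. Every compact connected subgroup is conjugate into $K$, so it suffices to find a class positive on $K$. Let $E$ be a $G$-CW classifying space for proper actions, and choose a point of $E^K$.

The kernel of $H_4(BK)\to H_4^G(E)=H_4(BG)$ is finite-dimensional. It therefore equals the kernel of $H_4(BK)\to H_4^G(Y)$ for some finite $G$-subcomplex $Y$ containing the chosen point. Dually, $H^4(BG)$ and $H^4_G(Y)$ have the same image in $H^4(BK)$. By (e)⇒(a) for $G\ltimes Y$, this image contains a positive class. ∎

Two further examples show which obstructions the criterion detects besides holonomy.

*Circle gerbes.* Consider a circle gerbe over a finite connected complex, with rational Dixmier–Douady class $D\in H^3$. Let $u$ generate $H^2(BU(1))$. In the Serre spectral sequence, $d_3u=\pm D$ and $d_3(u^2)=\pm2uD$. So a positive class exists exactly when the integral Dixmier–Douady class is torsion.

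*An obstruction in dimension five.* Let $SU(2)=Sp(1)$ act on the unit ball $D^8\subset\mathbb H^2$. Attach a $5$-cell with trivial isotropy along the boundary quotient $S^7/SU(2)=S^4$. Only one point of the resulting orbispace has nontrivial isotropy, so there is no holonomy, and no isotropy group has a central circle. Yet $H^4(BSU(2))\to H^4(S^4)$ is injective, and every global class vanishes on $S^4$. Hence there is no positive class, and all five conditions of Theorem B fail.
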